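\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Hb}{H_{\mathrm b}}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Coind}{Coind}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{Cusp forms and the bounded cohomology of $\PGL(n)$}
\author{Claude}
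\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 3$. We determine the systems of Hecke eigenvalues in the bounded cohomology of degree $2n-2$, with trivial coefficients, of the congruence subgroups of $\PGL(n,\Q)$. Leaving aside one-dimensional representations, they are exactly those of the cuspidal automorphic representations. In particular every Maass cusp form is seen by bounded cohomology, and there are no Eisenstein eigenclasses. The classes come from a cocycle on projective space that vanishes on all configurations fixed by the center of a proper Levi subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a congruence subgroup of $\PGL(n,\Q)$. By the work of Eichler and Shimura for $n=2$, and of Franke \cite{Franke} in general, the Hecke eigenvalues in the cohomology of $\Gamma$ are those of automorphic forms. Few cusp forms arise in this way, since the archimedean component must have the infinitesimal character of a finite-dimensional representation. The spherical (Maass) cusp forms never do.

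It is a long-standing problem to find a cohomological description of the remaining cusp forms. One answer is to take coefficients in a principal series: see Bruggeman, Lewis and Zagier \cite{BLZ}, Deitmar and Hilgert \cite{DH}, and, recently, Bruggeman, Choie, Miatello and Pohl \cite{BCMP}. In these descriptions the spectral parameter of the form must be known in advance, because it is built into the coefficients.

Another possibility is to keep trivial coefficients and to use \emph{bounded} cochains. In rank one this is known to detect the Laplace spectrum. Barge and Ghys \cite{BG} embedded the $2$-forms on a closed hyperbolic surface into its second bounded cohomology (see \cite{DFH} for recent developments). Burger and Monod \cite{BMsl2} showed that the spherical unitary representations of $\SL(2,\R)$ have nonzero continuous bounded cohomology in degree two. In higher rank the main results are vanishing theorems \cite{BM,MonodVT,MonodFlat}. In particular, Monod \cite{MonodVT} proved that up to degree $2n-3$ all the bounded cohomology of $\SL(n,\Z)$ comes from $\SL(n,\R)$. We know of no earlier result identifying the automorphic forms that contribute beyond this range.

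We shall identify them in the first remaining degree. Put $\G=\PGL(n)$, let $K\subset\G(\A_f)$ be a compact open subgroup, and set
\[
\Hb^q(K)=\Hb^q\bigl(\G(\Q),\ell^\infty(\G(\A_f)/K)\bigr)=\bigoplus_i \Hb^q(\Gamma_i,\C).
\]
The congruence groups $\Gamma_i$ are the stabilizers of representatives for the finitely many $\G(\Q)$-orbits on $\G(\A_f)/K$. The Hecke algebra $\mathcal H_K$ acts on this space through the coefficients. Fix a finite set $S$ of primes such that $K=K_S\prod_{p\notin S}\G(\Z_p)$, and let $\TT\subset\mathcal H_K$ be the commutative algebra of Hecke operators away from $S$. An \emph{eigensystem} is a homomorphism $\lambda:\TT\to\C$. It \emph{occurs} in a module if it has a nonzero eigenvector there. We call it \emph{abelian} if it belongs to a one-dimensional automorphic representation.

\begin{thm}\label{thm:main}
Let $n\geq3$. A non-abelian eigensystem occurs in $\Hb^{2n-2}(K)$ if and only if it belongs to a cuspidal automorphic representation $\pi=\pi_\infty\otimes\pi_f$ of $\G(\A)$ with $\pi_f^K\neq0$. Moreover, for every such $\pi$ and every $N$, the $\mathcal H_K$-module $\Hb^{2n-2}(K)$ contains a direct sum of $N$ copies of $\pi_f^K$.
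\end{thm}

There is no condition on $\pi_\infty$. At level one, the non-abelian eigensystems in $\Hb^{2n-2}(\PGL(n,\Z),\C)$ are therefore those of the everywhere unramified cusp forms. Among these are the Maass forms, of which there are infinitely many by Weyl's law \cite{Muller,LV}. Thus the Hecke eigenvalues of cusp forms can be defined from the abstract groups $\PGL(n,\Z)\subset\PGL(n,\Q)$, with no differential equation and no condition on constant terms. The same proof gives a local statement.

\begin{thm}\label{thm:local}
Let $n\geq3$ and let $\sigma$ be a generic irreducible unitary representation of $\PGL(n,\R)$. Then $\Hcb^{2n-2}(\PGL(n,\R),\sigma)$ is infinite-dimensional.
\end{thm}

Both halves of Theorem \ref{thm:main} rest on the fact that a proper Levi subgroup has a noncompact center. Such a center acts ergodically, so parabolic subgroups contribute nothing to bounded cohomology. This lets us extract a bounded Hecke eigenfunction from any eigenclass, and boundedness forces cuspidality. In the other direction, we would like to integrate a cusp form over maximal flats. These integrals diverge, and the directions of divergence are again the centers of Levi subgroups. We cancel all the divergences at once with a single cocycle that vanishes on every configuration fixed by such a center.

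Several ingredients have a history. The argument of \S\ref{sec:steinberg} is a discrete version of Monod's use of the Tits building in \cite{MonodVT}, carried one degree further. For $n=2$ our cocycle is a variant of that of Barge and Ghys. The degree $2n-2$ and the tensor square of the Steinberg module also appear in the rank filtration of algebraic $K$-theory \cite{Rognes,MPW}. The cycle of triangulated polygons in \S\ref{sec:cocycle} comes from the homology of complexes of $2$-connected graphs, computed in \cite{BBLSW}.

We treat only $\PGL(n)$ over $\Q$, and we say nothing about degrees above $2n-2$. We also do not assert that eigenclasses span $\Hb^{2n-2}(K)$. Since boundedness is not preserved by automorphisms of $\C$, Theorem \ref{thm:main} carries no implication for the algebraicity of Hecke eigenvalues.

\section{The cocycle for $\PGL(2)$, and a cycle for $\PGL(3)$}

This section describes the construction in the simplest cases. It is not used in the proofs.

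Let $n=2$. Choose Lipschitz functions $f,\chi$ on $\PP^1(\R)$ with disjoint supports, and put
\begin{gather*}
E(x_0,x_1)=f(x_0)\chi(x_1)-f(x_1)\chi(x_0),\\
F(x_0,x_1,x_2)=E(x_1,x_2)-E(x_0,x_2)+E(x_0,x_1).
\end{gather*}
For a bounded function $\varphi$ on $\Gamma\backslash\PGL(2,\R)$, consider
\begin{equation}\label{eq:rankone}
c(x)=\int_{\PGL(2,\R)}F(g^{-1}x)\varphi(g)\,dg .
\end{equation}
With $E$ in place of $F$, this would be the integral of a smoothing of $\varphi$ along a complete geodesic, which in general diverges. However, $F$ vanishes when two of its arguments coincide. If $F(g^{-1}x)\ne0$, then up to order $g^{-1}x=h(0,\infty,t)$, with $h$ in a fixed compact set. There $F$ is $O(\min(|t|,|t|^{-1}))$, which is integrable against $dt/|t|$. So \eqref{eq:rankone} is a bounded $\Gamma$-invariant $2$-cocycle.

For larger $n$, triples with a repeated entry are replaced by configurations in $\PP^{n-1}$ that lie in the union of two complementary subspaces. To test whether the resulting class is zero, we need a chain whose boundary consists of such configurations. For $n=2$ any triple will do. For $n=3$, take four points $s_0,\dots,s_3$ in general position in the plane. Let $d$ be the intersection of the lines $s_0s_1$ and $s_2s_3$, and $d'$ that of $s_1s_2$ and $s_3s_0$. In the boundary of
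\[
(s_0,s_1,s_2,s_3,d)-(s_0,s_1,s_2,s_3,d')
\]
the face $(s_0,s_1,s_2,s_3)$ cancels. Every other face consists of three collinear points and one further point.

\section{Coefficient modules, induction, and Hecke operators}\label{sec:prelim}

From now on $n\geq3$, except where we argue by induction on $n$. Write $G=\G(\R)$, and let $A\subset B\subset G$ be the diagonal and upper triangular subgroups. We write $\Lambda$ for $\PGL(n,\Q)$ regarded as a countable subgroup of $G$; it acts on every $G$-module by restriction.

A \emph{coefficient module} for a group is the dual of a separable Banach space with a continuous isometric action. We use the following standard facts \cite[Chapters 7, 8 and 10]{MonodBook}.
\begin{enumerate}
\item[(B1)] A short exact sequence of Banach $\Lambda$-modules gives a natural long exact sequence in $\Hb^*(\Lambda,\cdot)$. Hence bounded cohomology may be computed from any resolution by modules whose bounded cohomology vanishes in positive degrees.
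\item[(B2)] Let $L\subset\Lambda$ be a subgroup, $R\subset L$ a normal solvable subgroup, and $U$ a coefficient $L$-module. Let $\Coind_L^\Lambda U$ be the space of bounded $L$-equivariant maps $\Lambda\to U$. Then
\[
\Hb^q(\Lambda,\Coind_L^\Lambda U)\cong\Hb^q(L,U)\cong\Hb^q(L/R,U^R).
\]
If $U$ is a $\Lambda$-module, then $\Coind_L^\Lambda U\cong\ell^\infty(\Lambda/L,U)$.
\item[(B3)] For a coefficient $G$-module $W$, restriction from $\Hcb^q(G,W)$ to a lattice is injective. Since $\Lambda\supset\PGL(n,\Z)$, restriction to $\Lambda$ is injective too.
\end{enumerate}

Put $Y=\G(\Q)\backslash\G(\A)/K$, on which $G$ acts by right translation. Induction \cite[\S10.1]{MonodBook} gives an isomorphism
\begin{equation}\label{eq:induction}
\Hb^q(K)\cong\Hcb^q(G,L^\infty(Y)).
\end{equation}
Both sides are computed by the complex $L^\infty(G^{q+1}\times\G(\A_f)/K)^{\G(\Q)}$. In both cases the Hecke operators act through the last variable, so \eqref{eq:induction} is $\mathcal H_K$-equivariant.

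The space $Y$ has finitely many connected components. Accordingly
\[
L^\infty(Y)=W_1\oplus W_0,
\]
where $W_1$ consists of the locally constant functions and $W_0$ of the functions with integral zero on each component. Both summands are stable under $G$ and $\mathcal H_K$. By strong approximation, $W_1$ is spanned by one-dimensional automorphic representations. Only abelian eigensystems can therefore occur in $\Hcb^q(G,W_1)$.

Call $g\in G$ \emph{unbounded} if its powers do not lie in a compact set. Call a coefficient $G$-module \emph{ergodic} if no unbounded element fixes a nonzero vector. By the Howe--Moore theorem \cite{HM}, $W_0$ is ergodic, and so is every infinite-dimensional irreducible unitary representation of $G$.

\section{The Steinberg module and the cuspidality of eigenclasses}\label{sec:steinberg}

Put $r=n-1$. Let $\cT$ be the Tits building of $\Q^n$, whose simplices are the flags of proper nonzero subspaces. Let $C_j$ be the space of finite complex $j$-chains, with the $\ell^1$-norm. By the Solomon--Tits theorem \cite[\S4.5]{AB}, there is an exact sequence
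\begin{equation}\label{eq:ST}
0\to\St\to C_{r-1}\to\dots\to C_0\to C_{-1}=\C\to0,
\end{equation}
and $\St$ is spanned by the fundamental cycles of the apartments that contain any given chamber. We give $\St$ the norm induced from $C_{r-1}$.

\begin{lemma}\label{lem:contract}
The complex \eqref{eq:ST} has a contracting homotopy consisting of bounded maps.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset\Lambda$ be the upper triangular unipotent group. Every simplex of $\cT$ is $\mathcal N$-conjugate to exactly one simplex of the standard apartment, which is a sphere of dimension $r-1$. For a simplex $\tau$ of this apartment, possibly empty, the stabilizer $\mathcal N_\tau$ is generated by the root groups of the positive roots $\alpha$ with $\alpha\geq0$ on $\tau$.

Let $D_\tau$ be the intersection of the corresponding hemispheres $\{\alpha\geq0\}$. It contains $\tau$, it is fixed pointwise by $\mathcal N_\tau$, and it increases with $\tau$. It is either the whole sphere or star-shaped about an interior point of the positive chamber. Its reduced homology thus vanishes in degrees $\leq r-2$.

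By induction on $\dim\tau\leq r-2$, choose a chain $h(\tau)$ in $D_\tau$ with $\partial h(\tau)=\tau-h(\partial\tau)$. Extend $h$ by $h(u\tau)=uh(\tau)$ for $u\in\mathcal N$. This is well defined, and it is bounded because the apartment is finite. In top degree, $1-h\partial$ is a bounded projection onto $\St$.
\end{proof}

\begin{prop}\label{prop:steinberg}
Let $W$ be an ergodic coefficient $G$-module. Then $\Hb^{2r}(\Lambda,W)$ is isomorphic to the space of bounded $\Lambda$-equivariant bilinear maps $\St\times\St\to W$. The isomorphism commutes with all bounded $\Lambda$-endomorphisms of $W$.
\end{prop}

\begin{proof}
For a coefficient $\Lambda$-module $U$, let $U^\sharp$ be the space of bounded linear maps $\St\to U$. It is again a coefficient module. By Lemma \ref{lem:contract} we have an exact sequence
\begin{equation}\label{eq:resolution}
0\to U\to\ell^\infty(\cT_0,U)\to\dots\to\ell^\infty(\cT_{r-1},U)\to U^\sharp\to0,
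\end{equation}
where $\cT_j$ is the set of $j$-simplices. Each of the $r$ middle terms is a finite sum of modules $\ell^\infty(\Lambda/P,U)$, with $P$ the stabilizer of a nonempty flag. Let $R_P\subset P$ be the normal solvable subgroup of elements that act by scalars on each graded piece of the flag. Suppose that
\begin{equation}\label{eq:noinv}
U^{R_P}=0\quad\text{for all such }P.
\end{equation}
By (B2), the middle terms of \eqref{eq:resolution} then have no bounded cohomology in any degree. By (B1), we obtain natural isomorphisms $\Hb^{q+r}(\Lambda,U)\cong\Hb^q(\Lambda,U^\sharp)$.

We claim that \eqref{eq:noinv} holds for both $W$ and $W^\sharp$. Consider an apartment containing the flag of $P$, that is, a basis of $\Q^n$ adapted to this flag. Let $t$ multiply the basis vectors in the smallest member of the flag by $2$, and fix the others. Then $t$ is unbounded and lies in $R_P$, so $W^{R_P}=0$. Moreover $t$ fixes the fundamental cycle $s$ of the apartment. If $\beta\in W^\sharp$ is $R_P$-invariant, then $\beta(s)$ is fixed by $t$ and hence vanishes. These cycles $s$ span $\St$, so $\beta=0$.

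It follows that $\Hb^{2r}(\Lambda,W)\cong\Hb^{r}(\Lambda,W^\sharp)\cong(W^{\sharp\sharp})^\Lambda$, which is the assertion.
\end{proof}

\begin{cor}\label{cor:onlyif}
A non-abelian eigensystem $\lambda$ that occurs in $\Hb^{2n-2}(K)$ belongs to a cuspidal representation with a nonzero $K$-fixed vector.
\end{cor}

\begin{proof}
By \S\ref{sec:prelim}, $\lambda$ occurs in $\Hcb^{2r}(G,W_0)$, and by (B3) it occurs in $\Hb^{2r}(\Lambda,W_0)$. Proposition \ref{prop:steinberg} turns an eigenclass into a nonzero bilinear map whose values are $\lambda$-eigenvectors. We obtain a nonzero \emph{bounded} $\lambda$-eigenfunction $\varphi\in W_0\subset L^2(Y)$.

The continuous spectrum of $L^2(Y)$ is a sum of direct integrals of representations induced from the unitary twists of a discrete representation of a proper Levi subgroup. Fix $p\notin S$. In each such family, only countably many twists have a prescribed Satake parameter at $p$. So $\varphi$ lies in the discrete spectrum. By multiplicity one and strong multiplicity one for the discrete spectrum \cite{Shalika,JS,MW}, it lies in a single irreducible constituent $\pi$. Convolving $\varphi$ with a suitable test function, we find a nonzero bounded automorphic form in $\pi$.

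Suppose that $\pi$ is not cuspidal. By \cite{MW}, $n=md$ with $m>1$, and $\pi$ is the residual representation attached to a cuspidal representation of $\GL(d)$. Every nonzero form in $\pi$ has a nonzero constant term along the parabolic of type $(d,\dots,d)$. Under left translation by $\mathrm{diag}(t_1I_d,\dots,t_mI_d)$, with $t_i>0$, this constant term transforms by a character of absolute value
\[
\prod_{i=1}^m t_i^{\,d(d-1)(m+1-2i)/2}.
\]
A constant term of a bounded function is bounded, so $d=1$. Then $\pi$ is one-dimensional, contrary to hypothesis.
\end{proof}

\section{A cocycle that vanishes on decomposable configurations}\label{sec:cocycle}

Let $X=\PP(\R^n)$. A tuple of points of $X$ is \emph{decomposable} if it lies in $\PP(V_1)\cup\PP(V_2)$ for some decomposition $\R^n=V_1\oplus V_2$ with $V_1,V_2\neq0$. A \emph{frame} is an ordered $n$-tuple of independent points. The space of frames is $G/A$, with base point the standard frame $\mathbf e=(e_1,\dots,e_n)$.

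Chains on $X$ will be elements of the exterior algebra of $\Z[X]$. The boundary $\partial$ is the derivation with $\partial x=1$ for $x\in X$. Alternating functions $F$ on powers of $X$ are evaluated on chains by linearity, and $\delta F=F\circ\partial$.

\subsection{The polygon cycle}
Let $p=(p_0,\dots,p_n)$ be affinely independent points of $\R^n$. Think of $0,\dots,n$ as the vertices of a convex polygon, and identify the chord $\{i,j\}$ with the point $\R(p_i-p_j)$ of $X$. A set of chords is linearly independent exactly when it is a forest.

For $n\geq2$, the sets of pairwise noncrossing diagonals form a simplicial sphere $\Sigma$ of dimension $n-3$, whose facets are the triangulations \cite{Lee}. Let $[\Sigma]$ be a fundamental cycle, with $[\Sigma]=1$ for $n=2$. Let $s_0,\dots,s_n$ be the sides of the polygon, and put
\[
z(p)=s_0\wedge\dots\wedge s_n\wedge[\Sigma].
\]
For $n=1$, let $z(p)$ be the unique chord. In all cases $z(p)$ is a signed sum of $(2n-1)$-tuples.

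Let $n\geq2$. Since $\partial[\Sigma]=0$, each term of $\partial z(p)$ is obtained by deleting one side $s$ from a triangulated polygon. What remains is a union of two triangulated polygons, either of which may be a single edge. They meet only at the third vertex of the triangle on $s$, so their chords span complementary subspaces. Hence
\begin{equation}\label{eq:faces}
\text{every term of $\partial z(p)$ is decomposable.}
\end{equation}
If $p$ is rational, the decompositions are defined over $\Q$.

For a vertex $v$, let $p^v$ be the polygon with $p_v$ omitted, and let $V_v$ be the hyperplane spanned by its chords. Define a nonempty finite set $\cB(p)$ of frames recursively. For $n=1$ it consists of the unique chord. For $n\geq2$ it consists of the frames $(b',u)$, where $v$ is a vertex, $u$ is one of the two sides at $v$, and $b'\in\cB(p^v)$. Different choices give different frames, because $b'$ spans $V_v$ and $V_v$ determines $v$.

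\begin{lemma}\label{lem:main}
Let $n\geq1$ and let $\cU$ be a relatively compact neighborhood of $\mathbf e$ in $G/A$. There are a continuous semialgebraic alternating function $F:X^{2n-1}\to\R$ and a continuous function $\Psi\geq0$ on $G/A$, supported in $\cU$ and with $\Psi(\mathbf e)=1$, such that:
\begin{enumerate}
\item\label{it:cocycle} $\delta F=0$.
\item\label{it:vanish} $F$ vanishes on decomposable tuples.
\item\label{it:support} If $F(x)\neq0$, then some $n$ entries of $x$, suitably ordered, form a frame in $\cU$.
\item\label{it:value} For every $p$ we have $F(z(p))=\sum_{b\in\cB(p)}\epsilon_b\Psi(b)$. The signs $\epsilon_b=\pm1$ depend only on the sequence of chords that defines $b$.
\end{enumerate}
\end{lemma}

We postpone the proof to \S\ref{subsec:mainlemma}, and first explain how $F$ produces cohomology classes.

\subsection{Convergence}
\begin{prop}\label{prop:integrable}
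For $F$ as in Lemma \ref{lem:main},
\[
\sup_{x\in X^{2n-1}}\int_G|F(gx)|\,dg<\infty .
\]
\end{prop}

\begin{proof}
By (\ref{it:support}), it suffices to integrate over those $g$ that carry $n$ specified entries of $x$ into $\cU$. After translating $x$, we may assume that these entries are $\mathbf e$. Choose a compact semialgebraic set $\omega\subset G$ with $\omega\mathbf e\supset\cU$. The integral is then at most
\[
\mathrm{vol}(\cU)\int_A\sup_{h\in\omega}|F(hax)|\,da .
\]
Write $x_{l,i}$ for the homogeneous coordinates of $x_l$, and put
\[
\Delta(x)=\min_{\emptyset\neq I\subsetneq\{1,\dots,n\}}\ \max_{l,\ i\in I,\ j\notin I}\frac{|x_{l,i}x_{l,j}|}{\|x_l\|^2}.
\]
If $\Delta(x)=0$, then $x$ is decomposable and $F(hx)=0$ for all $h$. Both $\Delta(x)$ and $F(hx)$ are continuous semialgebraic functions on the compact set $\omega\times X^{2n-1}$. The \L ojasiewicz inequality \cite[Cor.~2.6.7]{BCR} gives $C,\eta>0$ with $|F(hx)|\leq C\Delta(x)^\eta$ on this set.

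Suppose that $\Delta(ax)\geq e^{-T}$. Join $i$ to $j$ if, for some $l$, both $x_{l,i}$ and $x_{l,j}$ are nonzero and
\[
\Bigl|\log\frac{|a_ix_{l,i}|}{|a_jx_{l,j}|}\Bigr|\leq T .
\]
The resulting graph on $\{1,\dots,n\}$ has an edge across every cut, so it is connected. A spanning tree, together with a choice of $l$ for each edge, confines $\log|a|$ to a parallelepiped of volume $O(T^{n-1})$. The number of such choices depends only on $n$. Thus $\{a:\Delta(ax)\geq e^{-T}\}$ has measure $O(T^{n-1})$, uniformly in $x$. It follows that $\int_A\Delta(ax)^\eta\,da$ is bounded.
\end{proof}

Let $W$ be a coefficient $G$-module and let $w\in W$. By Proposition \ref{prop:integrable}, the weak-$*$ integral
\begin{equation}\label{eq:cw}
c_w(x)=\int_GF(g^{-1}x)\,gw\,dg
\end{equation}
defines a bounded, alternating, $G$-equivariant cocycle $X^{2n-1}\to W$. It is weak-$*$ Borel, so we may evaluate it on tuples of probability measures by integration. Fix a smooth probability measure $\nu$ on $X$. Then
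\[
(g_0,\dots,g_{2n-2})\mapsto c_w(g_0\nu,\dots,g_{2n-2}\nu)
\]
is a norm-continuous bounded homogeneous cocycle on $G$. We denote its class by $[c_w]\in\Hcb^{2n-2}(G,W)$. The map $w\mapsto[c_w]$ is linear, and for $W=W_0$ it commutes with $\mathcal H_K$.

\subsection{A test for nonvanishing}
Fix once and for all a rational polygon $p$, and write $z=z(p)$ and $\cB=\cB(p)$.

\begin{prop}\label{prop:test}
Let $W$ be ergodic. If $[c_w]=0$, then $c_w(z)=0$.
\end{prop}

\begin{proof}
Put $X_\Q=\PP(\Q^n)$ and $I^q=\ell^\infty(X_\Q^{q+1},W)$. These modules form a resolution of $W$. We first show that $\Hb^j(\Lambda,I^q)=0$ for $j>0$.

Given a tuple in $X_\Q$, write its span as $V'=V_1\oplus\dots\oplus V_m$, where the $V_i$ are nonzero, the tuple lies in $\bigcup\PP(V_i)$, and $m$ is maximal. Its stabilizer $L$ consists of the elements that act by a scalar on each $V_i$. So there are finitely many stabilizers up to conjugacy. It follows that $I^q$ is a finite sum of modules $\Coind_L^\Lambda\ell^\infty(\mathcal O,W)$, where $\mathcal O$ is a countable set with trivial action.

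If $V'=\Q^n$, then $L$ is abelian, and we apply (B2) with $R=L$. Otherwise we apply (B2) with the unipotent group $R=\mathrm{Hom}(\Q^n/V',V')$. It is abelian and normal in $L$, and by ergodicity it fixes no nonzero vector. In both cases the cohomology vanishes in positive degrees.

Fix $o\in X_\Q$. Pullback by $\gamma\mapsto\gamma o$ is a morphism from $I^\bullet$ to the standard resolution of $W$. By (B1) it induces an isomorphism
\[
H^q\bigl((I^\bullet)^\Lambda\bigr)\cong\Hb^q(\Lambda,W).
\]
This isomorphism sends $c_w$, restricted to rational tuples, to the restriction of $[c_w]$ to $\Lambda$. Indeed, the two cocycles on $\Lambda$ differ by the coboundary of the bounded cochain
\[
\sum_i(-1)^ic_w(\gamma_0\nu,\dots,\gamma_i\nu,\gamma_io,\dots,\gamma_{2n-3}o).
\]

If $[c_w]=0$, we therefore have $c_w=\delta\beta$ on rational tuples, for some $\beta\in(I^{2n-3})^\Lambda$. We may take $\beta$ alternating. A tuple that is decomposable over $\Q$ is fixed by an unbounded element of $\Lambda$, so $\beta$ vanishes on it. By \eqref{eq:faces}, $c_w(z)=\beta(\partial z)=0$.
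\end{proof}

\section{The proof that every cusp form occurs}

It remains to compute $c_w(z)$ when $w$ lies in a generic representation. By Lemma \ref{lem:main}(\ref{it:value}), it is a signed sum of averages over finitely many cosets of $A$. We shall separate these terms by their supports on the flag variety. This is possible for $n\geq3$, where the $A$-orbits have positive codimension.

\subsection{Nonvanishing at the real place}

\begin{prop}\label{prop:local}
Let $\sigma$ be a generic irreducible unitary representation of $G$, and let $N\geq1$. There are a function $F$ as in Lemma \ref{lem:main} and vectors $f_1,\dots,f_N\in\sigma$ such that $c_{f_1}(z),\dots,c_{f_N}(z)$ are linearly independent.
\end{prop}

We begin by fixing a model of $\sigma$. A generic irreducible representation is a full standard module \cite[Thm.~6.2]{Vogan}. Thus $\sigma$ is induced from a representation $\tau$ of a parabolic subgroup $P\supset B$ with blocks of size $1$ or $2$. Here $\tau$ is a tensor product of characters and of twists of discrete series of $\GL(2,\R)$; it need not be unitary. Since $n\geq3$, we have $P\neq G$.

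By the Casselman--Wallach theorem \cite[Ch.~11]{Wallach}, the space $\sigma^\infty$ of smooth vectors is the space of smooth functions $f:G\to\tau^\infty$ with the usual left equivariance under $P$. The group acts by right translation. The same applies to the contragredient. So every smooth $f'$ in the representation induced from $\tilde\tau$ defines a bounded functional on $\sigma$, given on $\sigma^\infty$ by
\[
\langle f,f'\rangle=\int_{P\backslash G}\langle f(y),f'(y)\rangle\,dy .
\]
Embed each discrete series factor of $\tau$ in a principal series, and let $\ell:\tau^\infty\to\C$ be evaluation at the identity. Then $\ell\circ f$ transforms on the left by a character of $B$.

Let $d$ be the size of the last block of $P$. Let $\Omega\subset P\backslash G$ be the open set where all $d\times d$ minors of the last $d$ rows are nonzero. Right translation by $a\in A$ multiplies suitable ratios of these minors by $a_i/a_j$. Hence there is a smooth map $\alpha:\Omega\to A$ with $\alpha(ya)=\alpha(y)a$, and
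\[
\Omega\cong\Omega_1\times A,\qquad\Omega_1=\alpha^{-1}(1).
\]
Let $\cD\subset\sigma^\infty$ consist of the functions whose support modulo $P$ is a compact subset of $\Omega$. For $f\in\cD$ and $y\in G$ lying over $\Omega$, put
\[
Jf(y)=\int_Af(ya)\,da .
\]
The integrand has compact support.

\begin{lemma}\label{lem:interpolate}
Let $y_1,\dots,y_m\in G$ lie over $\Omega$ and belong to distinct double cosets $By_iA$. Then $f\mapsto\bigl(\ell(Jf(y_i))\bigr)_i$ maps $\cD$ onto $\C^m$.
\end{lemma}

\begin{proof}
After multiplying by elements of $A$, we may assume that all $y_i$ lie over $\Omega_1$. They are distinct modulo $B$.

We claim that the functionals $f\mapsto\ell(f(y_i))$ are linearly independent on $\sigma^\infty$. Since $\sigma^\infty$ is a module over $C^\infty(P\backslash G)$, it is enough to treat points in one fiber of $B\backslash G\to P\backslash G$. The fiber is a product of projective lines, one for each discrete series factor, so it is enough to treat one factor. In the circle model, a discrete series contains $e^{ik\theta}$ for all large $k$ of one parity. Evaluations at points $\theta$ that are distinct modulo $\pi$ are then independent, by the Vandermonde determinant. This proves the claim.

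Take $f_0\in\sigma^\infty$ with prescribed values $\ell(f_0(y_i))$. Let $\eta_1\in C_c^\infty(\Omega_1)$ equal $1$ at the images of the $y_i$, and let $\eta_2\in C_c^\infty(A)$ approximate the Dirac mass at the identity. Then $f=(\eta_1\otimes\eta_2)f_0$ lies in $\cD$, and $\ell(Jf(y_i))$ approximates $\ell(f_0(y_i))$. The image of $\cD$ is thus a dense subspace of $\C^m$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $n\geq3$, and let $g_1,\dots,g_m\in G$ be distinct in $G/A$. For every $N$ there are $y_1,\dots,y_N\in G$ such that the $Nm$ elements $y_ig_j$ lie over $\Omega$ and belong to distinct double cosets in $B\backslash G/A$.
\end{lemma}

\begin{proof}
For $y\in G$, let $v$ be the last row of $y$ and $w$ the first column of $y^{-1}$. The rational map
\[
\iota(y)=[v_1w_1:\dots:v_nw_n]
\]
is left $B$-invariant and right $A$-invariant. Up to scalars, the pairs $(v,w)$ that arise are all the pairs of nonzero vectors on the quadric $\mathcal Q:\sum v_iw_i=0$. As $n\geq3$, the map $\iota$ is not constant.

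Suppose that $k\in G$ satisfies $\iota(yk)=\iota(y)$ identically. Then for $i\neq j$ we have
\[
(vk)_i\,(k^{-1}w)_i\,v_jw_j=(vk)_j\,(k^{-1}w)_j\,v_iw_i\qquad\text{on }\mathcal Q .
\]
The section $\mathcal Q\cap\{v_j=0\}$ is a quadric of rank $2n-2\geq4$. It is therefore irreducible and spans the hyperplane $v_j=0$. One of the four linear forms on the right must vanish on it, and so be proportional to $v_j$. That form can only be $(vk)_j$. Since this holds for every $j$, we have $k\in A$.

Consequently each of the conditions $\iota(y_ig_j)\neq\iota(y_{i'}g_{j'})$, for $(i,j)\neq(i',j')$, holds on a nonempty Zariski open subset of $\G^N$. So does the condition that all $y_ig_j$ lie over $\Omega$. Any real point of the intersection will do.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Write each $b\in\cB$ as $g_b\mathbf e$. The $g_b$ are distinct in $G/A$. By Lemmas \ref{lem:generic} and \ref{lem:interpolate}, we can find $y_1,\dots,y_N$ lying over $\Omega'=\bigcap_b\Omega g_b^{-1}$ and $f_1,\dots,f_N\in\cD$ with
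\begin{equation}\label{eq:matrix}
\sum_{b\in\cB}\epsilon_b\,\ell\bigl(Jf_j(y_ig_b)\bigr)=\delta_{ij}.
\end{equation}

Apply Lemma \ref{lem:main} with $\cU$ small. We can write $\Psi(g\mathbf e)=\kappa\int_A\psi(ga)\,da$, where $\kappa>0$, and $\psi\geq0$ is continuous, has integral $1$, and is supported in a small neighborhood of the identity. Put
\[
f^\psi=\int_G\psi(h^{-1})\,\sigma(h)f\,dh .
\]
As the support of $\psi$ shrinks, $f_j^\psi$ tends to $f_j$ in $\sigma^\infty$, with support in a fixed compact subset of $\Omega$. We fix $\cU$ and $\psi$ so that $f_j^\psi\in\cD$ and the matrix \eqref{eq:matrix} remains invertible when $f_j$ is replaced by $f_j^\psi$.

Let $f$ be a linear combination of the $f_j$, and let $f'$ have compact support in $\Omega'$. Since $g^{-1}z=z(g^{-1}p)$, Lemma \ref{lem:main}(\ref{it:value}) gives
\begin{align*}
\langle c_f(z),f'\rangle
&=\sum_b\epsilon_b\int_G\Psi(g^{-1}g_b\mathbf e)\,\langle\sigma(g)f,f'\rangle\,dg\\
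&=\kappa\sum_b\epsilon_b\int_A\int_G\psi(h^{-1})\,\langle\sigma(g_bah)f,f'\rangle\,dh\,da\\
&=\kappa\int_{P\backslash G}\Bigl\langle\sum_b\epsilon_b\,Jf^\psi(yg_b),\,f'(y)\Bigr\rangle\,dy .
\end{align*}
The integrands in the second line have compact support, because $A$ acts properly on $\Omega$. This justifies both the separation of the terms and the changes in the order of integration.

Suppose that $c_f(z)=0$. Since $f'$ is arbitrary, $\sum_b\epsilon_bJf^\psi(yg_b)=0$ for all $y$ over $\Omega'$. Taking $y=y_i$ and applying $\ell$, we see that all the coefficients of $f$ vanish.
\end{proof}

\subsection{Construction of the cocycle}\label{subsec:mainlemma}

\begin{proof}[Proof of Lemma \ref{lem:main}]
We use induction on $n$. For $n=1$, take $F=\Psi=1$. Let $n\geq2$, and let $F',\Psi'$ be the functions for $V'=\R^{n-1}\times\{0\}$ and a small neighborhood $\cU'$ of its standard frame. For $u\in X$ outside $\PP(V')$, let $\pr_u:\R^n\to V'$ be the projection along $u$. We represent points of $X$ by unit vectors, and we fix a small $\varepsilon>0$.

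Choose a continuous semialgebraic function $\rho\geq0$ on $X$, supported within $\varepsilon$ of $e_n$, with $\rho(e_n)=1$. For $c\in\R^{n-1}$, put $\xi_c(x)=x_n+\sum_{i<n}c_ix_i$. For a hyperplane $V$, define
\[
\chi_0(V)=\max(0,\,1-\|c\|/\varepsilon)\quad\text{if }V=\ker\xi_c,\qquad\chi_0(V)=0\quad\text{if }e_n\in V .
\]
For $y=(y_l)\in X^{2n-3}$, define
\[
m(y)=\min_{c}\Bigl(\|c\|+2n\max_l|\xi_c(y_l)|\Bigr),\qquad\chi(y)=\max(0,\,1-m(y)/\varepsilon).
\]
The function $\chi$ is continuous, semialgebraic and symmetric. On its support, every $y_l$ has last coordinate at most $\varepsilon$ in absolute value, and so is far from the support of $\rho$. Hence
\[
\theta(u,y)=\rho(u)\,\chi(y)\,F'(\pr_uy),
\]
taken to be zero when $\rho(u)\chi(y)=0$, is continuous and semialgebraic. It is alternating in $y$. We set
\[
E(x_0,\dots,x_{2n-3})=\sum_j(-1)^j\,\theta\bigl(x_j,(x_0,\dots,\widehat{x_j},\dots,x_{2n-3})\bigr),\qquad F=\delta E .
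\]
Then $F$ is alternating, and (\ref{it:cocycle}) is clear.

If $\theta(u,y)\neq0$, then $u$ is close to $e_n$, and each $y_l$ is within $O(\varepsilon)$ of $\pr_uy_l$. By (\ref{it:support}) for $F'$, some $n-1$ of the $y_l$ are close to $e_1,\dots,e_{n-1}$. This proves (\ref{it:support}), provided $\varepsilon$ and $\cU'$ are small.

For the other two properties we need two facts about $\theta$.

\smallskip
(a) \emph{Suppose that $(u,y)$ lies in $\PP(V_1)\cup\PP(V_2)$, where $\R^n=V_1\oplus V_2$, $V_1\ne0$ and $u\in\PP(V_2)$. Then $\theta(u,y)=0$, unless $V_2=u$ and $y$ lies in $\PP(V_1)$.}

Assume that $\rho(u)\chi(y)\neq0$, so that no $y_l$ equals $u$. If $\dim V_2\geq2$, then $V'=\pr_uV_1\oplus\pr_uV_2$ is a decomposition for $\pr_uy$, and $F'(\pr_uy)=0$. If $V_2=u$, then every $y_l$ lies in $\PP(V_1)$.

\smallskip
(b) \emph{If $y$ lies in a hyperplane $V$ that does not contain $u$, then}
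\[
\theta(u,y)=\rho(u)\,\chi_0(V)\,F'(\pr_uy).
\]

Clearly $\chi(y)\geq\chi_0(V)\geq0$, so we may assume that $\theta(u,y)\neq0$. Then $n-1$ of the $y_l$ are within $1/2n$ of $\pm e_1,\dots,\pm e_{n-1}$. In particular $V=\ker\xi_{c_0}$ for some $c_0$. For any $c$, the number $\xi_c(y_l)$ is the inner product of $c-c_0$ with the first $n-1$ coordinates of $y_l$. It follows that $\|c-c_0\|\leq2n\max_l|\xi_c(y_l)|$. Thus $m(y)=\|c_0\|$ and $\chi(y)=\chi_0(V)$.

\smallskip
We now prove (\ref{it:vanish}). Restrict $E$ to tuples in $\PP(V_1)\cup\PP(V_2)$. By (a), it is a sum of contributions $E_u$, one for each summand that is a line $u$. Let $V$ be the other summand. The function $E_u$ is alternating and vanishes on tuples that do not contain $u$. By (b), it satisfies $E_u(u,y)=\rho(u)\chi_0(V)F'(\pr_uy)$ for $y$ in $\PP(V)$.

The coboundary $\delta E_u$ vanishes on tuples that do not contain $u$. By alternation it also vanishes on those containing $u$ twice. On the remaining tuples,
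\[
\delta E_u(u,y)=-\rho(u)\,\chi_0(V)\,(\delta F')(\pr_uy)=0 .
\]
So $F=0$ on $\PP(V_1)\cup\PP(V_2)$.

Finally we compute $F(z(p))=E(\partial z(p))$. A term of $\partial z(p)$ is a triangulated polygon with one side $s$ deleted. By \eqref{eq:faces} and (a), an edge $u$ of this term contributes to $E$ only if it is by itself one of the two pieces described before \eqref{eq:faces}. This happens exactly when $s$ and $u$ are the two sides at a vertex $v$, and the triangulated polygon contains the chord $d_v$ joining the two neighbors of $v$.

For $n\geq3$, the link of $d_v$ in $\Sigma$ is the sphere attached to $p^v$, and $d_v$ is a side of $p^v$. So for fixed $v$ and $u$ these contributions add up to $\pm\theta(u,z(p^v))$. The same is evident for $n=2$. By (b),
\[
F(z(p))=\sum_v\ \sum_{u\text{ a side at }v}\pm\,\rho(u)\,\chi_0(V_v)\,F'\bigl(z(\pr_up^v)\bigr),
\]
with signs that do not depend on $p$. By induction, (\ref{it:value}) holds with
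\[
\Psi(b)=\rho(b_n)\,\chi_0\bigl(\mathrm{span}(b_1,\dots,b_{n-1})\bigr)\,\Psi'(\pr_{b_n}b_1,\dots,\pr_{b_n}b_{n-1}).
\]
This function is continuous and nonnegative, and $\Psi(\mathbf e)=1$. It is supported in $\cU$ once $\varepsilon$ and $\cU'$ are small.
\end{proof}

\subsection{Deduction of Theorems \ref{thm:main} and \ref{thm:local}}

Let $\sigma$ be generic, and take $F$ and $f_1,\dots,f_N$ from Proposition \ref{prop:local}. By Proposition \ref{prop:test}, the classes $[c_{f_j}]\in\Hcb^{2n-2}(G,\sigma)$ are linearly independent. Since $N$ is arbitrary, Theorem \ref{thm:local} follows.

Now let $\pi$ be cuspidal, with $\pi_f^K\neq0$. Its archimedean component is generic \cite{Shalika}, so Proposition \ref{prop:local} applies to $\sigma=\pi_\infty$. By Proposition \ref{prop:integrable}, the map $f\mapsto c_f(z)$ is a bounded operator on $\pi_\infty$. After a small perturbation we may therefore assume that the $f_j$ are finite under a maximal compact subgroup of $G$.

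For $v_1,\dots,v_N\in\pi_f^K$, the vector $\varphi=\sum_jf_j\otimes v_j$ is then a cusp form on $Y$. It is bounded and orthogonal to $W_1$, so it lies in $W_0$. We obtain an $\mathcal H_K$-equivariant map
\[
(\pi_f^K)^{\oplus N}\longrightarrow\Hcb^{2n-2}(G,W_0)\subset\Hb^{2n-2}(K),\qquad(v_j)\longmapsto[c_\varphi].
\]
Suppose that $[c_\varphi]=0$. By Proposition \ref{prop:test},
\[
0=c_\varphi(z)=\sum_jc_{f_j}(z)\otimes v_j\qquad\text{in }L^2(Y).
\]
The vectors $c_{f_j}(z)$ are linearly independent, so every $v_j$ is zero. The map is thus injective. Together with Corollary \ref{cor:onlyif}, this proves Theorem \ref{thm:main}. \qed

\end{document}
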